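\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inter}{int}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\EE}{\mathbb E}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\begin{center}
{\Large\bf Volume Expansion, Physical Measures\\[3pt] and Pesin's Entropy Formula}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ be a $C^1$-generic diffeomorphism of a closed manifold and let $K$ be a compact invariant set with a dominated splitting $E\oplus F$ such that volume is expanded along $F$. We prove that Lebesgue almost every point attracted by $K$ lies in the basin of one of finitely many physical measures, and that these measures are hyperbolic and satisfy Pesin's entropy formula. The set need not be isolated and no subbundle need be uniformly expanded. The formula persists for all $C^1$-nearby maps. As a consequence, a generic diffeomorphism of a $3$-manifold has either infinitely many sinks or sources, or finitely many physical measures that describe almost every orbit. Another consequence is that Pesin's formula holds on an open and dense set of the $C^1$ volume-preserving diffeomorphisms with a dominated splitting, where Sun and Tian had obtained a residual set.
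\end{abstract}

\section{Introduction}

Ruelle \cite{Ru} bounded the metric entropy of an invariant measure by the sum of its positive Lyapunov exponents. Equality, which is Pesin's entropy formula, holds for the volume of a $C^{1+\alpha}$ conservative diffeomorphism \cite{Pe,Ma}, and for $C^2$ diffeomorphisms it characterizes SRB measures \cite{LY}. In class $C^1$, Sun and Tian \cite{ST} showed that an absolutely continuous measure with a dominated splitting $E\oplus F$ has entropy at least the sum of the exponents along $F$. Together with the theorem of Bochi and Viana \cite{BV}, this gave them the formula for generic conservative diffeomorphisms, previously known on surfaces \cite{Ta}.

A generic dissipative diffeomorphism has no absolutely continuous invariant probability \cite{AB}. The corresponding question concerns the measures observed along Lebesgue typical orbits. Do these measures exist, are there finitely many, and do they satisfy the formula? This is a $C^1$-generic form of a conjecture of Palis \cite{Pa}. The answer is positive for generic expanding circle maps \cite{CQ} and generic hyperbolic attractors \cite{Qi}, and hence, by Araujo's theorem \cite{Ar}, for generic surface diffeomorphisms with finitely many sinks. Beyond hyperbolicity, the inequality of Sun and Tian holds for the limit measures of typical orbits \cite{CCE,CYZ}, and physical measures have been constructed under assumptions on the signs of the central exponents \cite{BoV,ABV,Ya}. Generic finiteness of quasi-attractors is known for partially hyperbolic sets with one-dimensional center \cite{CPS}.

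In this paper we answer the question for every invariant set on which some dominating bundle expands volume. This weak form of hyperbolicity is present in every nontrivial robustly transitive set \cite{BDP}, and also in wild examples with no topological attractor \cite{BLY}. We deduce a three-dimensional dichotomy in the spirit of Araujo's, and an open and dense version of the theorem of Sun and Tian.

The closest work is the research announcement of J.~Rodriguez Hertz \cite{RH} on stable ergodicity of conservative diffeomorphisms. It describes a perturbation that mixes exponents for all Gibbs states of a uniformly expanded lamination at once, and another that makes these states satisfy Pesin's formula. We follow the same principle of acting on all relevant measures together. In our setting there is no lamination and no invariant volume, so the Gibbs states have to be replaced. We define \emph{states} by counting crossings between discs along $F$ and discs along $E$. The count is almost submultiplicative, by a chain--antichain argument reminiscent of \cite{ACP}. We then show that a random perturbation at a small scale is sampled fairly by every state, although the states are known only after the perturbation is chosen. Transversality by random perturbation goes back to Tsujii \cite{Ts}, and our concentration estimate is of the type in \cite{Ja}. The perturbations we apply are those of \cite{BV} and of \cite{SW,BaB}, randomized in the spirit of \cite{Bo,ACW}.

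\section{Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. We write $\mathfrak m(A)=\|A^{-1}\|^{-1}$. Generic means belonging to a suitable residual set.

\begin{Def}
Let $K$ be a compact invariant set of $f\in\Diff^1(M)$.

(1) An invariant splitting $T_KM=E\oplus F$ with constant dimensions is \emph{dominated} if, for some $n$, $\|Df^n|_{E_x}\|\le\frac12\mathfrak m(Df^n|_{F_x})$ for all $x\in K$. We allow $E=0$.

(2) $K$ is \emph{volume expanding} if it has a dominated splitting with $F\ne0$ and $|\det Df^n|_F|\ge2$ on $K$ for some $n$.

(3) An ergodic measure is \emph{regular} if it has no zero exponent and its splitting $E^-\oplus E^+$, according to the signs of the exponents, extends to a dominated splitting over its support.
\end{Def}

Put $e_n(x)=\frac1n\sum_{t<n}\delta_{f^tx}$. The \emph{basin} of $\mu$ is the set where $e_n(x)\to\mu$, and $\mu$ is \emph{physical} if its basin has positive volume. An open set $U$ is \emph{trapping} if $f(\overline U)\subset U$. A \emph{quasi-attractor} is a chain recurrence class with arbitrarily small trapping neighborhoods. Pesin's entropy formula for $\mu$ reads
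$$h_\mu(f)=\int\sum_{\lambda_i(x)>0}\lambda_i(x)\,d\mu .$$

\begin{Thm}\label{main}
Let $f$ be generic in $\Diff^1(M)$ or in $\Diff^1_\vol(M)$, and let $K$ be any volume expanding set of $f$. There are regular measures $\mu_1,\dots,\mu_s$ $(s\ge0)$, whose supports are disjoint quasi-attractors contained in $K$, and a neighborhood $V$ of $K$, with the following properties.

(1) Each $\mu_i$ satisfies Pesin's entropy formula, and its basin contains Lebesgue almost every point near its support. Almost every $x$ with $\omega(x)\subset V$ lies in one of these basins.

(2) Let $g\in\Diff^1(M)$ be close enough to $f$. For almost every $x$ with $\omega_g(x)\subset V$, every limit of the empirical measures of $x$ under $g$ is hyperbolic and satisfies Pesin's entropy formula.

(3) If moreover $g$ is $C^2$, it has $s$ ergodic hyperbolic SRB measures whose basins contain almost every such $x$.
\end{Thm}

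Volume expansion extends to the maximal invariant set of a neighborhood, and every $\omega$-limit set lies in one chain recurrence class. By compactness of the chain recurrent set we obtain a global statement.

\begin{Cor}\label{cor}
Let $f\in\Diff^1(M)$ be generic, and suppose that each chain recurrence class is a sink or is volume expanding. Then $f$ has finitely many physical measures, they are ergodic and hyperbolic, they satisfy Pesin's entropy formula, and their basins cover Lebesgue almost all of $M$.
\end{Cor}

In dimension three only the Newhouse phenomenon can violate this hypothesis.

\begin{Thm}\label{three}
If $\dim M=3$, a generic $f\in\Diff^1(M)$ has infinitely many sinks or sources, or satisfies the conclusion of Corollary \ref{cor}.
\end{Thm}

{\bf Remark.} We do not prove this dichotomy for $\dim M\ge4$. What is missing is that classes not accumulated by sinks or sources are volume expanding. We also say nothing about orbits attracted to classes that are accumulated by sinks.

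\medskip
For conservative maps every dominated splitting is volume expanding. This yields the following.

\begin{Thm}\label{cons}
Among the maps in $\Diff^1_\vol(M)$ with a nontrivial dominated splitting on $M$, there is an open and dense set of maps for which every absolutely continuous invariant measure is hyperbolic and satisfies Pesin's entropy formula. Every $C^2$ diffeomorphism, conservative or not, that is $C^1$-close to such a map has an SRB measure whose basin has full volume.
\end{Thm}

{\bf Remark.} The last sentence contains the $C^1$-density of stable ergodicity under domination, announced in \cite{RH}. We do not use that announcement.

\section{Proof of Theorem \ref{main}}

For the map $g$ under consideration we write $x_t=g^t(x)$ and $S_n\phi=\sum_{t<n}\phi\circ g^t$. An orbit \emph{$\rho$-follows} a sequence $(u_t)$ if $d(x_t,u_t)\le\rho$ at all the times considered.

\subsection{Crossing families and states}

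Let $K$ be a compact $f$-invariant set with a dominated splitting $E\oplus F$, and let $k=\dim F$. Take an adapted metric \cite{Go} and cover a neighborhood of $K$ by finitely many small compact charts. We take coordinates $(x^E,x^F)\in\mathbb R^{d-k}\times\mathbb R^k$ that nearly identify $E$ and $F$ isometrically with the two factors.

Two points of a chart are \emph{horizontal} if $|x^E-y^E|\le|x^F-y^F|$, and \emph{vertical} if the opposite weak inequality holds. By Kirszbraun's theorem a pairwise horizontal set lies on a \emph{horizontal graph}, that is, the graph of a $1$-Lipschitz map $D:\mathbb R^k\to\mathbb R^{d-k}$. Vertical graphs are defined symmetrically.

Fix $q_1\ge1$ and a small $\gamma>0$. Let $a$ be a continuous extension to $M$ of $q_1^{-1}\log\mathfrak m(Df^{q_1}|_F)-2\gamma$. Extend $F$ continuously and put $J_n(x)=|\det Dg^n|_{F_x}|$. The usual cone estimates give a compact neighborhood $N$ of $K$, a neighborhood $\U\subset\Diff^1(M)$ of $f$ and $r>0$ with the following properties. Each ball of radius $100r$ centered in $N$ lies in a chart, and $a$ varies by less than $\gamma/2$ on it. For $g\in\U$, $n\ge1$, and distinct orbits that $50r$-follow a sequence $u_0,\dots,u_n$ in $N$:
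\begin{itemize}
\item[(F1)] If $x_0,y_0$ are horizontal in some chart, then $x_n,y_n$ are not vertical in any chart.
\item[(F2)] The ratio $d(x_n,y_n)/d(x_0,y_0)$ is at least $C^{-1}e^{\sum_{t<n}a(u_t)+\gamma n}$ if $x_0,y_0$ are horizontal, and at most $Ce^{\sum_{t<n}a(u_t)-\gamma n}$ if $x_n,y_n$ are vertical.
\item[(F3)] Replacing $F_x$ by any horizontal plane changes $J_n(x)$ by a bounded factor. So $J_{n+n'}$ is comparable to $J_n\cdot J_{n'}\circ g^n$. Also
$|\log (J_n(x)/J_n(y))|\le C+C\sum_{t<n}\|Dg(x_t)-Dg(y_t)\|$.
\end{itemize}
We call these data a \emph{frame} for $F$. It is \emph{volume expanding} if $J_n\ge C^{-1}e^{cn}$ on all orbit segments in $N$. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on the frame.

\begin{Def}
An \emph{$n$-family} is a set $Y$ of points whose orbits stay in $N$ during $[0,n]$, which is pairwise horizontal in one chart at time $0$ and pairwise vertical in one chart at time $n$. The \emph{weight} of $Y$ is $\sum_Y1/J_n$. For a function $w\ge0$ put
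$$Z_n(w)=\sup_Y\sum_{x\in Y}\frac{w(x)}{J_n(x)},$$
and for a set $A$ put $Z_n(A)=Z_n(1_A)$.
\end{Def}

By (F1), distinct members of a family are more than $50r$ apart at some time. So the $n$-families have bounded cardinality and form a compact set.

Let $D$ be a horizontal graph and $W$ a vertical graph. The fibers of
$$\Theta(y)=\big(y^E-D(y^F),\ y_n^F-W(y_n^E)\big)$$
are $n$-families, and the Jacobian of $\Theta$ is comparable to $J_n$. For a Borel set $A$ of points staying in $N$ during $[0,n]$, the area formula gives
\begin{equation}\label{area}
\Leb(A)\le CZ_n(A),\qquad \Leb\{y\in A:|y_n^F-W(y_n^E)|\le\sigma\}\le C\sigma^kZ_n(A).
\end{equation}

The next lemma is the basic property of families.

\begin{Lem}\label{cut}
For $q$ large, $s\ge1$, $n>s+q$ and $w,w'\ge0$,
$$Z_n(w\cdot w'\circ g^{s+q})\le C^{\,q+s/q}\,Z_s(w)\,Z_{n-s-q}(w').$$
\end{Lem}

{\bf Proof.} Let $Y$ be an $n$-family. At the cost of a factor $C^q$, we may assume that its members $r$-follow one sequence during $[s,s+q]$. Fix charts at the times $s$ and $s+q$. Put $u=w/J_s$ and $v=(w'/J_{n-s-q})\circ g^{s+q}$. For $Y'\subset Y$, let $A(Y')$ be the largest sum of $u$ over a subset that is pairwise vertical at time $s$. Let $B(Y')$ be the largest sum of $v$ over a subset that is pairwise horizontal at time $s+q$. Then $A(Y)\le Z_s(w)$ and $B(Y)\le Z_{n-s-q}(w')$. We compare $\sum_{Y'}uv$ with $A(Y')B(Y')$ by induction on a bound $\sigma$ for the diameter of $g^s(Y')$.

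If $\sigma\le re^{-Cs}$, the members of $Y'$ have stayed close since time $0$. They are then pairwise horizontal at time $s+q$, and $\sum_{Y'} uv\le A(Y')B(Y')$.

In general, let $\lambda$ be a constant multiple of the bound given by (F2) for the distance of vertical pairs at time $s+q$. Divide $Y'$ into groups $Y_i$ according to the cube of side $\lambda$ that contains $x^F_{s+q}$, and keep only the heaviest of the $2^k$ parity classes of cubes. Members of different groups are then horizontal at time $s+q$. Members of one group are within $C\lambda$ at that time. By (F2), if they are horizontal at time $s$, their distance at time $s$ is less than $\sigma_1=Ce^{-2\gamma q}\sigma$.

Divide each $Y_i$ into subgroups $Y_{ij}$ according to the cube of side $\sigma_1$ that contains $x_s^E$, again keeping the heaviest parity class. Members of different subgroups of $Y_i$ are vertical at time $s$, and each $g^s(Y_{ij})$ has diameter at most $C\sigma_1\le e^{-\gamma q}\sigma$. We have lost a factor $2^d$ in $\sum uv$, and
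$$\sum_{i,j}A(Y_{ij})B(Y_{ij})\le\sum_iA(Y_i)B(Y_i)\le A(Y')B(Y').$$
The induction ends after $1+Cs/q$ steps. Now use (F3). \hfill$\Box$

\medskip
By (F1), dropping $j$ steps at either end of a family costs a factor $C^j$. So we can cut a family at several times, losing $C^q$ for each cut and $C^{n/q}$ in total. We always take the lost steps from intervals on which no condition is imposed.

For $\phi\in C^0(M)$ and a probability $\mu$, put
$$P_g(\phi)=\limsup_n\tfrac1n\log Z_n(e^{S_n\phi}),\qquad R_g(\mu)=\inf_\phi\Big(P_g(\phi)-\int\phi\,d\mu\Big).$$
If $R_g(\mu)>-\infty$, then $\mu$ is invariant and supported in $N$, as one sees by testing coboundaries and multiples of $d(\cdot,N)$. We call $\mu$ a \emph{state} of $g$ if $R_g(\mu)\ge0$.

We say that $g_j\in\U$ converges \emph{weakly} to $f\in\U$ if it converges uniformly and, for each $n$, the functions $J_n$ of $g_j$ and of $f$ eventually differ by a factor bounded independently of $n$. Convergence in $C^1$ is a special case.

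\begin{Lem}\label{states}
(a) Let $R_g(\mu)$ be finite, $n$ large and $q=\lceil\sqrt n\rceil$. For every Borel function $\Phi$ bounded above,
$$(n+q)R_g(\mu)+\int\Phi\,d\mu\le\log Z_n(e^\Phi)+C\sqrt n.$$

(b) $R_g(\mu)$ is upper semicontinuous in $(g,\mu)$, for weak convergence of $g$. Suppose $R_f<\alpha$ on a closed set $\mathcal C$ of probabilities. Then there are a neighborhood $\mathcal C'$ of $\mathcal C$ and $C',c'>0$ such that $Z_n\{e_n\in\mathcal C'\}\le C'e^{(\alpha-c')n}$ for all $n$. This bound is uniform over all late terms of any sequence converging weakly to $f$.

(c) For Lebesgue almost every $x$ whose forward orbit stays in $N$, every limit of $e_n(x)$ is a state.

(d) Every state satisfies $h_\mu(g)\ge\lim\frac1n\int\log J_n\,d\mu$.

(e) If $\mu$ is a state and $R_g\le0$ on the measures carried by $\supp\mu$, then almost every ergodic component of $\mu$ is a state.
\end{Lem}

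{\bf Proof.} (a) Let $\Phi$ be continuous and $\phi=\Phi/(n+q)$. A Birkhoff sum of $\phi$ is the average of the sums of $\Phi$ over the $n+q$ residue classes of times. So its exponential is at most the sum of their exponentials. Lemma \ref{cut} gives $(n+q)P_g(\phi)\le\log Z_n(e^\Phi)+C\sqrt n$, which implies (a). By compactness of the set of families, the inequality passes to decreasing limits of continuous functions. It then passes to Borel functions by inner regularity of $\mu$.

(b) By compactness, for fixed $n$ the upper limit of $Z_n(e^{S_n\phi})$ for $g_j$ is at most a fixed multiple of its value for $f$. Take $n$ large and iterate Lemma \ref{cut} with $q=\lceil\sqrt n\rceil$. For any $\eta>0$ and large $j$, we get $Z_T(e^{S_T\phi})\le C'e^{(P_f(\phi)+\eta)T}$ for all $T$. This proves the semicontinuity. Each $\mu\in\mathcal C$ has a $\phi$ with $P_f(\phi)-\int\phi\,d\mu<\alpha$, so the bound follows from Chebyshev's inequality and a finite cover of $\mathcal C$.

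(c) Combine (b), \eqref{area} and the Borel--Cantelli lemma.

(d) Let $\mathcal P$ be a finite partition of diameter less than $r$, and let $\mathcal P_n=\bigvee_{t=0}^ng^{-t}\mathcal P$. The function $\Phi(x)=\log J_n(x)+\log\mu(\mathcal P_n(x))$ has $Z_n(e^\Phi)\le1$. Apply (a).

(e) Let $\alpha>P_g(\phi)$. Let $\Phi=(S_n\phi-n\alpha)^+$ on $\supp\mu$ and $\Phi=-\infty$ elsewhere. By (b), $Z_n(e^\Phi)\le e^{o(n)}$. By (a), almost every component gives $\phi$ an integral at most $\alpha$. Let $\phi$ range over a countable dense set. \hfill$\Box$

\medskip
Part (d) is the analogue for states of the inequality of Sun and Tian. Part (a) shows that being a state depends only on the map near the support of the measure.

An interval $[s,t]$ is \emph{rising} for $x$ if $\sum_{j\le i<t}a(x_i)\ge-\gamma(t-j)/2$ for all $j\in[s,t]$. It is \emph{falling} if $\sum_{s\le i<j}a(x_i)\le\gamma(j-s)/2$ for all $j\in[s,t]$. Cutting at the maximum of $j\mapsto S_ja(x)$ divides any interval into a rising interval followed by a falling one. These two satisfy the inequalities with $0$ in place of $\gamma$.

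Let $\sigma$ be small, $\sigma'\le\sigma e^{-Cn}$, and let $x_0,\dots,x_n$ lie at distance more than $C\sigma$ from the complement of $N$. Suppose that $[0,n]$ is falling and that $W$ is a vertical graph through $x_n$. The \emph{box} of $x$ is
$$B(x)=\{y:\ d(x_t,y_t)\le C\sigma e^{-\gamma t/2}\text{ for }0\le t\le n,\ \ |y_n^F-W(y_n^E)|\le\sigma'\}.$$
Pull back along the orbit the translates of $W$ by at most $\sigma'$. By (F1) and (F2) we get vertical graphs of radius $\sigma$ contained in $B(x)$. Hence, with $D$ flat, $\Theta(B(x))$ contains a product of balls of radii $\sigma$ and $\sigma'$, and
\begin{equation}\label{box}
\int_{B(x)}J_n\,d\Leb\ge c\,\sigma^{d-k}\sigma'^{\,k}.
\end{equation}
For a rising interval the box is defined symmetrically, within $\sigma'$ of a horizontal graph through $x_0$. Then \eqref{box} holds with $\sigma$ and $\sigma'$ exchanged. Let $\Delta$ bound the ratio of two values of $J_n$ on a box.

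\begin{Lem}\label{peel}
Let $Y$ be an $n$-family whose members admit boxes of size $\sigma$.

(a) Suppose that $[0,s]$ is rising for all members. Then there is $Y'\subset Y$, whose members $r$-follow one orbit during $[0,s]$, such that the weight of $Y$ is at most $C\Delta\sigma^{-d}$ times the weight of the family $g^s(Y')$ on $[s,n]$.

(b) Suppose that $[s,n]$ is falling for all members. Then there is $Y'\subset Y$, whose members $r$-follow one orbit during $[s,n]$, such that the weight of $Y$ is at most $C\Delta\sigma^{-d}Z^*$ times the weight of $Y'$ on $[0,s]$. Here $Z^*\ge1$ is any bound for the weights of families of length at most $n-s$ that stay within $C\sigma$ of the orbits of $Y$.
\end{Lem}

{\bf Proof.} Dropping one step at the outer end, we may assume that the members lie well inside their chart there. For (a), go through $Y$ in order of decreasing $1/J_s$, and keep a point unless it $r$-follows during $[0,s]$ a point already kept. The kept points lie on one horizontal graph. Their boxes are disjoint and lie within $\sigma'$ of it. By \eqref{box}, the sum of $1/J_s$ over them is at most $C\Delta\sigma^{-d}$. Attach each member to a kept point that it follows and that is not later in the order. By (F1), each class is a family on $[s,n]$; let $Y'$ be the heaviest. The proof of (b) is symmetric, with the total volume of the boxes bounded by \eqref{area}. \hfill$\Box$

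\medskip
Here is a consequence that we use twice. Let $L\subset\inter N$ be compact and $f$-invariant, and suppose that all states of $f$ on $L$ have only positive exponents along $F$. These states form a compact set. So we can choose $q_1$ and $\gamma$ such that $a$ has positive integral for all of them. This requires shrinking $N,\U,r$, but it does not change the charts or the states near $L$. By Lemma \ref{states}(b), $Z_n\{S_na\le0\}$ is bounded, for orbits near $L$ and $g$ near $f$ in $C^1$. Cut each orbit at the maximum of $S_ja$ and apply Lemma \ref{peel}(a). We get
\begin{equation}\label{nosur}
Z_n\{\text{orbits near }L\}\le C'n\,\Delta\,\sigma^{-d}.
\end{equation}

\subsection{Random perturbations are seen by all states}

Fix a volume expanding frame, $f\in\U$, and a compact invariant set $L\subset\inter N$. Let $L_\delta$ be compact sets that accumulate only on $L$ as $\delta\to0$. In this subsection and the next, $o(1)$ refers to $\delta\to0$.

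Take a maximal $\delta$-separated set of \emph{centers} $z_i\in M$, and volume-preserving charts with uniform bounds around them. Let $\zeta_i$ be independent and uniform in the unit ball. Let $\tau_i$ be a volume-preserving diffeomorphism supported in $B(z_i,3\delta)$, equal on $B(z_i,2\delta)$ to the translation by $\delta^3\zeta_i$, and $O(\delta)$-close to the identity in $C^2$. Let $\tau_\omega$ be the composition of the $\tau_i$ in a fixed order.

A \emph{random $\eps$-perturbation} is a family $g_\omega=f_\omega\circ\tau_\omega\in\U$ that depends on independent variables $\omega_i=(\zeta_i,\theta_i)$, with $\theta_i$ independent of $\zeta_i$. We require the following, uniformly in $\omega$, for some integer $m$ independent of $\delta$.
\begin{itemize}
\item[(P1)] $g_\omega$ is $\eps$-close to $f$ in $C^1$ and $\delta$-close in $C^0$. Its derivative varies by $o(1)$ over distances $o(\delta^{3/2})$.
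\item[(P2)] The germ of $f_\omega$ at $x$ depends only on the $\theta_i$ with $z_i$ within $\delta^{3/4}$ of one of $x,f^{-1}x,\dots,f^{-m}x$.
\end{itemize}
We say that $x$ \emph{meets} $\omega_i$ if $z_i$ is within $2\delta^{3/4}$ of one of these points. An orbit segment is \emph{simple} if its points are pairwise more than $\delta^{1/2}/2$ apart. Let $\psi_\omega$ be uniformly bounded Borel functions such that $\psi_\omega(x)$ is determined by the variables met by $x_0,\dots,x_T$, with $T$ independent of $\delta$. Put $\psi^-_\omega(x)=\inf_{B(x,\delta^2)}\psi_\omega$.

\begin{Prop}\label{transfer}
Let $\eps$ be small, depending only on the frame. Let $P_0\ge0$ and $\alpha\in\mathbb R$. Assume:
\begin{itemize}
\item[(A)] For every $\eta>0$ and small $\delta$, and all $\omega$ and $n$, the $n$-families of $g_\omega$ that stay within $\delta^{\eps/2}$ of $L_\delta$ have weight at most $\delta^{-C\eps}e^{(P_0+\eta)n}$.
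\item[(B)] For every $\beta>0$ there is $c_\beta>0$ such that, for small $\delta$ and $n\ge\log(1/\delta)$, the set of $x$ for which $x_0,\dots,x_n$ is simple, stays within $\delta$ of $L_\delta$, and has $S_n\psi_\omega(x)\ge(\alpha+\beta)n$, has expected volume at most $e^{(P_0-c_\beta)n}$.
\end{itemize}
Then for every $\beta>0$ there is $\eta>0$ with the following property. For every small $\delta$ there is $\omega$ such that
$$\int\psi_\omega^-\,d\mu\le\alpha+\beta$$
for all $\mu$ supported in $L_\delta$ with $R_{g_\omega}(\mu)\ge P_0-\eta$.
\end{Prop}

{\bf Proof.} All the families below stay in $L_\delta$. On an interval of length $n$, write $X\preceq X'$ if, for every $\eta>0$, we have $X\le\delta^{-C\eps}e^{\eta n}X'$ for all small $\delta$. Points of a box of size $\sigma\le\delta^\eps$ are more than $\delta^2$ apart during at most $C\log(1/\delta)$ steps. So $\Delta\preceq1$, by (F3) and (P1). We apply Lemma \ref{peel} with $\sigma=\delta^\eps$.

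We will choose constants $1\ll A_0\ll A_1$ depending on $\beta$. In Steps 1 and 2 all lengths are at most $A_1\log(1/\delta)$. The constants $C,c$ do not depend on $A_0,A_1$. Let $\ell=\lfloor c\log(1/\delta)\rfloor$, with $c$ so small that orbits of $\delta^{1/3}$-close points, under any two of the maps $f,g_\omega$, remain $\delta^{1/4}$-close for $3\ell$ steps in both directions.

\smallskip
\emph{Step 1: negligible sets.} A set $A$ of segments of length $n\ge10\ell$ is \emph{negligible} if $Z_n(A)\preceq\delta^ce^{P_0n}$.

The segments that $20r$-follow a given sequence, during a given interval of length at least $\ell/5$, form a negligible set. Indeed, cut out that interval by Lemma \ref{cut}. A family on it has one member, whose weight is at most $Ce^{-c\ell}$ by volume expansion, and (A) bounds the other two pieces. In particular, the segments that pass within $\delta^{1/2}$ of a given point form a negligible set.

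Call a segment \emph{recurrent} if $d(x_s,x_t)\le\delta^{1/2}$ for some $s\in[3\ell,n-3\ell]$ and $t\in[0,n]\setminus\{s\}$. We claim that recurrent segments are negligible. Such a segment $r$-follows itself along two disjoint intervals $I$ and $I+\Delta_0$ of length $\lfloor\ell/2\rfloor$. If $|s-t|<\ell$, take for $\Delta_0$ a multiple of $|s-t|$ in $[\ell,2\ell]$. Cut $I$ at the maximum of the sums of $a$. We get a subinterval $I'$ of length at least $\ell/5$ such that $I'$ is rising or $I'+\Delta_0$ is falling. There are only polynomially many positions in $n$, so we may fix them.

In the rising case, cut just before $I'$ and apply Lemma \ref{peel}(a). The remaining family follows one prescribed sequence during $I'+\Delta_0$, so the previous bound applies. In the falling case, cut just after $I'+\Delta_0$ and apply Lemma \ref{peel}(b). The remaining family follows a prescribed sequence during $I'$. This proves the claim.

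\smallskip
\emph{Step 2: marked segments.} Let $C_1$ be a large constant of the frame, $n\ge A_0\log(1/\delta)$ and $n'\ge C_1n$. A segment of length $n+n'$ is \emph{marked} in either of two cases:
\begin{itemize}
\item $[0,n]$ and $[n,n+n']$ are falling, and $S_n\psi^-_\omega(x)\ge(\alpha+\beta)n$;
\item $[0,n']$ and $[n',n'+n]$ are rising, and $S_n\psi^-_\omega(x_{n'})\ge(\alpha+\beta)n$.
\end{itemize}

{\bf Claim.} If $A_0$ is large, then with probability $1-o(1)$ the marked segments are negligible for all $n,n'$.

\smallskip
Consider the falling case. By Lemma \ref{peel}(b), it suffices to bound the weight on $[0,n]$ of a family $Y$ whose members $2r$-follow, during $[n,n+n']$, one sequence $u$ from a fixed finite $r$-net. They are pairwise vertical at time $n+n'$. By (F2) they end within $\lambda=Ce^{\sum a(u_t)-\gamma n'}$ of a point $z$ of a fixed $e^{-Cn'}$-net. The number of pairs $(u,z)$ is at most a power of $1/\delta$. Fix one.

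Let $\mathcal T$ be the set of points that $2r$-follow $u$ and end within $\lambda$ of $z$. By (F2), horizontal pairs in $\mathcal T$ are less than $\sigma'=\delta^3e^{-Cn}$ apart, because $n'\ge C_1n$. So $\mathcal T$ lies within $\sigma'$ of a vertical graph $W$. Let $I(u)$ be the set of variables met, for some $\omega$, by some orbit that $2r$-follows $u$. The set $\mathcal T$ depends only on these variables. We condition on them, so that $W$ is fixed.

Remove from $Y$ the recurrent members, and those that come within $\delta^{1/2}$ of a center of $I(u)$ during $[2\ell,n-2\ell]$. The latter $3r$-follow a piece of $u$ of length $\ell$. So, by Step 1, what we remove is negligible. Let $X$ be the weight of the rest.

Give each remaining member a box with parameters $\delta^3$ and $\sigma'$, using the translate of $W$ through its endpoint. These boxes are disjoint. By \eqref{box}, the box of $x$ has volume at least $v/J_n(x)$, where $v=\delta^C\sigma'^{\,k}$. The boxes lie in the set $\mathcal A(\omega)$ of points $y$ such that:
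\begin{itemize}
\item $y$ is not recurrent and avoids the centers of $I(u)$ in the sense above, with $\delta^{1/2}/2$ in place of $\delta^{1/2}$;
\item the middle part $[4\ell,n-4\ell]$ of its orbit satisfies the conditions in (B) with $\beta/2$;
\item $d(y_n,W)\le C\sigma'$.
\end{itemize}
For the second property we use that $A_0$ is large. We assert that
\begin{equation}\label{first}
\EE\Leb(\mathcal A)\le\delta^{-C}\sigma'^{\,k}e^{(P_0-c_{\beta/2})n}.
\end{equation}
Take $y_{4\ell}$ as the variable of integration, which costs $\delta^{-C}$. Fix a center $z_i$ within $\delta$ of $y_{n-3\ell}$, which costs $C\delta^{-d}$. It is not a center of $I(u)$, and the orbit uses $\zeta_i$ only at this time. Given all the other variables, the next point has density at most $C\delta^{-3d}$. It must land in a set of volume at most $\delta^{-C}\sigma'^{\,k}$, namely the preimage of the neighborhood of $W$ under the remaining steps, computed with $\zeta_i=0$. The middle part of the orbit meets neither $\omega_i$ nor $I(u)$, so (B) applies to it in spite of the conditioning. This proves \eqref{first}.

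Let $s=\lceil(\log\delta)^2\rceil$. Choose $s$ members one after another. Each must avoid the $\delta^{1/2}$-balls around the points $f^j(x_t)$, $|j|\le m$, $0\le t\le n$, of all members $x$ chosen before. By Step 1, the forbidden members have weight $\preceq\delta^ce^{P_0n}$. So either $X\preceq\delta^ce^{P_0n}$, or the allowed $s$-tuples have total product weight at least $(X/2)^s$.

Points in the boxes of an allowed tuple meet disjoint sets of variables. So in the second case $(vX/2)^s$ is at most the volume $\mathcal V(\omega)$ of the set of tuples in $\mathcal A^s$ that meet disjoint sets of variables. The event that $y\in\mathcal A$ and $y$ meets exactly a given set of variables depends only on those variables and on $I(u)$. Summing over disjoint sets and using independence, we get $\EE\mathcal V\le(\EE\Leb\mathcal A)^s$. By Markov's inequality and \eqref{first}, outside an event of probability $2^{-s}$ we have
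$$X\le4\,\EE\Leb(\mathcal A)/v\le\delta^{-C}e^{(P_0-c_{\beta/2})n}\le\delta e^{P_0n},$$
if $A_0$ is large. The exceptional event does not depend on $Y$, and $2^{-s}$ is smaller than every power of $\delta$. So we can sum over $n,n',u,z$.

The rising case is symmetric. The common past confines the initial points of the block of length $n$ to the $C\sigma'$-neighborhood of a horizontal graph, which has volume at most $C\sigma'^{\,d-k}$. We use a variable $\zeta_i$ at time $3\ell$ of the block. The point at time $4\ell$ then has density at most $\delta^{-C}$, and (B) gives \eqref{first} with $d-k$ in place of $k$. The rest is unchanged, and the Claim is proved.

\smallskip
\emph{Step 3: marked segments are rare.} Fix $\omega$ as in the Claim and put $n_1=\lfloor A_1\log(1/\delta)\rfloor$. Let $\mathcal M$ be the set of points whose first $n_1$ iterates contain a marked segment. An orbit of length $T'$ with $v$ visits to $\mathcal M$ contains at least $v/(3n_1)-1$ marked segments at mutual distance at least $n_1$. Choose $t=c/(6A_1)$, with $c$ as in the definition of negligible sets. Cut out these segments by Lemma \ref{cut}, and use the Claim on them and (A) between them. For orbits in $L_\delta$, any fixed $\eta>0$ and small $\delta$, we get
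$$Z_{T'}\big(e^{tS_{T'}1_{\mathcal M}}\big)\le C_\delta\,e^{(P_0+\eta)T'}\sum_s\binom{T'}{s}\delta^{(c/2-C\eps)s}\le C_\delta\,e^{(P_0+2\eta)T'}.$$
Let $T'\to\infty$ in Lemma \ref{states}(a). Every $\mu$ as in the statement has $t\mu(\mathcal M)\le3\eta$. We take $\eta=\beta t/3$, so that $\mu(\mathcal M)\le\beta$.

\smallskip
\emph{Step 4: a good time scale.} Let $b$ be a large integer, and put $N_j=b^j\lceil A_0\log(1/\delta)\rceil$ and $a_j=S_{N_j}a/N_j$. In $L^2(\mu)$,
$$\|a_j\|^2-\|a_{j+1}\|^2=\frac1b\sum_{i<b}\|a_j\circ g_\omega^{iN_j}-a_{j+1}\|^2 .$$
Among the first $j_*$ values of $j$ there is one for which this is at most $C/j_*$. Given $\beta'>0$, take $b$ large and then $j_*$ large. For this $j$ and all $x$ outside a set of measure $\beta$, the function $t\mapsto S_ta(x)$ is within $\beta'N_{j+1}$ of a linear function on $[0,N_{j+1}]$. These choices do not depend on $\mu$ or $\delta$, and they determine $A_1$.

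Suppose that the slope is nonpositive. Within $C\beta'N_{j+1}$ of any time there is then a time from which all later intervals in $[0,N_{j+1}]$ are falling: maximize $S_ta-\gamma t/2$ over the later times. If the slope is positive, the symmetric statement holds for rising intervals.

Consider the block of length $n_*=\lfloor N_{j+1}/(8C_1)\rfloor$ that starts in the middle of $[0,N_{j+1}]$. If $\beta'$ is small and the average of $\psi^-_\omega$ on this block is at least $\alpha+2\beta$, then a small move of its endpoints produces a marked segment. So that average is less than $\alpha+2\beta$ outside a set of measure $2\beta$. By invariance, $\int\psi_\omega^-d\mu\le\alpha+O(\beta)$. As $\beta$ is arbitrary, the proposition follows. \hfill$\Box$

\medskip
The following criterion gives (B).

\begin{Lem}\label{azuma}
Consider the points $x$ for which $f^{-m}x,\dots,f^Tx$ are pairwise $\delta^{1/2}/4$ apart and within $\delta^{1/2}$ of $L_\delta$. Suppose that, uniformly for these $x$, the expectation of $\psi_\omega(x)$ is at most $\alpha+o(1)$, given all variables whose centers are farther than $\delta^{2/3}$ from $x,\dots,f^Tx$. Then (B) holds with $P_0=0$.
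\end{Lem}

{\bf Proof.} Fix an initial point and reveal the variables in the order in which its orbit meets them. Consider the times $t$ in one residue class modulo $T+1$. Stop at the first such $t\ge m$ at which $x_t$ fails the assumption, or some $f^jx_t$, $0\le j\le T$, is within $\delta^{2/3}$ of a revealed center. For the segments in (B) this can happen only in the last $T+m$ steps. Before stopping, $\psi_\omega(x_t)$ has conditional expectation at most $\alpha+o(1)$. Apply Azuma's inequality in each residue class and integrate over the initial point. \hfill$\Box$

\subsection{States of generic diffeomorphisms}

A frame remains valid for nearby maps and invariant sets. So we can fix a countable list of frames that serves all cases. We also fix a countable family $\mathcal N$ of compact sets that contains arbitrarily small neighborhoods of every compact set. Only countably many semicontinuous functions and open sets of maps occur below. We take $f$ to be a continuity point of each function and to lie on the boundary of none of the sets.

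\begin{Lem}\label{generic}
Let $f$ be generic in $\Diff^k(M)$ or $\Diff^k_\vol(M)$, where $k=1$ or $2$. Take a volume expanding frame for $f$ and a measure $\mu$ supported in $\inter N$. Then $R_f(\mu)\le0$. If $\mu$ is a state, it is also a state for every other frame, volume expanding or not, whose region contains $\supp\mu$ in its interior.
\end{Lem}

{\bf Proof.} Take $N'\in\mathcal N$ containing $\supp\mu$ and lying in the interiors of the regions concerned. Let $L$ be its maximal invariant set. We use $g_\omega=f\circ\tau_\omega$, which converges to $f$ in the given topology. Choose $L_\delta$ to contain all $g_\omega$-invariant subsets of $N'$.

The maximum of $R_g$ over the measures on $N'$ is upper semicontinuous in $g$, hence continuous at $f$. Suppose that its value $P_0$ at $f$ is positive. Then (A) holds by Lemma \ref{states}(b), and (B) is trivial for $\psi=1$ and $\alpha=0$. By Proposition \ref{transfer}, the maximum for some $g_\omega$ is at most $P_0-\eta$, with $\eta$ independent of $\delta$. This contradicts continuity.

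So (A) holds with $P_0=0$. If $\mu$ is a state but is not one for the second frame, there are $\phi$ and $\alpha$ with $P'_f(\phi)<\alpha<\int\phi\,d\mu$, where $P'$ refers to the second frame. By \eqref{area} and Lemma \ref{states}(b) for that frame, (B) holds for $\psi=\phi$. So for some $g_\omega$ arbitrarily close to $f$, all states on $N'$ stay a fixed distance away from $\mu$. This contradicts continuity at $f$ of the set of states on $N'$. \hfill$\Box$

\medskip
For such $f$ we may therefore speak of the states on a volume expanding set without naming a frame. By Lemma \ref{states}(d,e), their ergodic components are states and have positive entropy. A regular state is a state for $E^+$, so by Ruelle's inequality it satisfies Pesin's formula.

The next lemma is the linear part of the perturbation of Bochi and Viana \cite{BV}, in a periodic form. Given vectors $v,w$ and a function $H$, the field $\Xi_H=(\partial_wH)v-(\partial_vH)w$ is divergence free. Fix a smooth $\mathbb Z^2$-periodic function $H_0$ on $\mathbb R^2$ that equals $-|y|^2/2$ for $|y|\le1/4$. A \emph{twist} is a field $\Xi_H$ with
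$$H=\kappa\,H_0\big((v^*,w^*)+\theta\big),$$
where the covectors $v^*,w^*$ are dual to $v,w$ and the phase $\theta$ is uniform in $\mathbb T^2$.

\begin{Lem}\label{linear}
Given $\eps>0$ there is $m_0$ with the following property. Let $|\cdot|_t$, $0\le t\le m_0$, be Euclidean norms on a space $V=X\oplus Y$. Suppose that some $v\in X$ and $w\in Y$ satisfy $|v|_0=|w|_0=1$ and $|w|_{m_0}\ge|v|_{m_0}/2$. Then there are twists $\Xi_0,\dots,\Xi_{m_0}$ with $\|D\Xi_t\|_t\le\eps$ such that, at any given point and with probability at least $1/100$, the derivative $B$ of the composition of their time-one maps satisfies $BX\cap Y\neq0$.
\end{Lem}

{\bf Proof.} Where its phase lies in the disc of radius $1/4$, a twist rotates the $(v^*,w^*)$-coordinates by the angle $\kappa$. This has probability $\pi/16$. Let $\alpha$ be a small multiple of $\eps$ and let $\Lambda=\alpha^{-3}$.

If $X$ and $Y$ make an angle less than $\alpha$ at some time, one rotation suffices.

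Suppose next that there are $i<j$ and vectors $x\in X$, $y\in Y$, of norm one at time $i$, with $|y|_j>\Lambda|x|_j$. At time $i$ rotate the direction of $x$ to that of $x+\alpha y$. At time $j$ this direction is $\alpha$-close to $y$, and a second rotation with an independent phase finishes.

Otherwise $|v|_t/(2\Lambda)\le|w|_t\le\Lambda|v|_t$ for all $t$. Let $v^*$ vanish on $Y$ and be the coordinate along $v$ of the $|\cdot|_0$-orthogonal projection on $X$. Let $w^*$ vanish on $X$ and be the coordinate along $w$ of the $|\cdot|_{m_0}$-orthogonal projection on $Y$. Since the second case fails,
$$|v^*(x)|\le\Lambda|x|_t/|w|_t\ \ (x\in X),\qquad |w^*(y)|\le2\Lambda|y|_t/|v|_t\ \ (y\in Y).$$
The angles are at least $\alpha$. So the twist with $\kappa=\pi/(2m_0)$ has derivative $O_\alpha(1/m_0)$ in each of the norms. Use it $m_0$ times with the same phase. It sends $v$ to $\pm w$. \hfill$\Box$

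\medskip
We need to discard certain trapping regions. A \emph{rule}, defined on an open set of maps, declares some trapping regions of each map \emph{admissible}. We require that a region $U$ admissible for $f$ remain admissible for every $g$ in the open set that is close to $f$ in $C^0$, and close to $f$ in $C^1$ on $\overline U$. Let $X(g)$ be the complement of the union of the admissible regions. It is compact and upper semicontinuous in $g$. We will use countably many rules.

From now on $f$ is generic in $\Diff^1(M)$ or $\Diff^1_\vol(M)$. All perturbations $g_\omega$ preserve volume when $f$ does.

\begin{Prop}\label{exist}
Let $N'\in\mathcal N$. Suppose that its maximal invariant set has a dominated splitting $E_1\oplus\dots\oplus E_l$, and that $N'$ lies inside a volume expanding frame for $E_l$. For a rule $X$, let $\Gamma(g)$ be the set of states of $g$ supported in $N'\cap X(g)$. Assume that $\Gamma=\Gamma(f)$ is not empty, and that the splitting is the finest dominated one on the support of each ergodic member of $\Gamma$.

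Then $\Gamma$ contains a regular measure. If it contains only one, it has no other element.
\end{Prop}

{\bf Proof.} Let $L$ be the maximal invariant set of $N'\cap X(f)$. Cover the complement of $X(f)$ by admissible regions $U_1,U_2,\dots$. The maximal invariant sets of $N'\setminus(U_1\cup\dots\cup U_j)$ decrease to $L$, and they avoid $\overline U_1,\dots,\overline U_j$. Let $L_\delta$ be small neighborhoods of these sets, with $j=j(\delta)$ tending to infinity slowly. We take $f_\omega=f$ outside the $\delta^{1/4}$-neighborhood of $L_\delta$. Then $U_1,\dots,U_{j(\delta)}$ remain admissible, and all measures in $\Gamma(g_\omega)$ are supported in $L_\delta$.

To each center $z_i$ near $L_\delta$ attach a nearest point of $L$, whose linear data we use. Let $\rho_i$ be a bump function at scale $\delta$, equal to $1$ on $B(z_i,2\delta)$ and supported in $B_i=B(z_i,3\delta)$. Put $s=\delta^{3/2}$. A Hamiltonian $H$ on the tangent space is \emph{inserted} at $z_i$ by taking, in the chart, the time-one map of the field $\Xi_{\tilde H}$ with $\tilde H(y)=s^2\rho_i(y)H(y/s)$. The cutoff contributes only $o(1)$ to the derivative.

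\smallskip
\emph{Step 1: each ergodic $\mu\in\Gamma$ has a single exponent along each $E_j$.}
Let $V=E_j$, $d'=\dim V\ge2$ and $w_p=p(d'-p)$. The quantity
$$\gamma_p(A)=\log\|\wedge^pA\|-(p/d')\log|\det A|$$
is nonnegative and subadditive. Put $\Lambda_p(g,\mu)=\lim\frac1n\int\gamma_p(Dg^n|_V)\,d\mu$. Its maximum over $\Gamma(g)$ is upper semicontinuous in $g$, hence continuous at $f$. Let $\kappa$ be the maximum of $\Lambda_p(f,\mu)/w_p$ over $0<p<d'$ and $\mu\in\Gamma$, and fix a $p$ attaining it. We suppose $\kappa>0$ and derive a contradiction.

Fix $\beta>0$ very small compared with $\kappa$. By subadditivity and compactness there is $T_0$ such that the functions $\phi_i=\gamma_i(Df^{T_0}|_V)/T_0$, extended continuously, have integrals less than $\kappa w_i+\beta$ for all measures in $\Gamma$. Take $\eps$ so small that, for all $g$ that are $C\eps$-close to $f$,
\begin{equation}\label{upper}
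\gamma_p(Dg^n|_V)\le S_n\phi_p+\beta n+CT_0
\end{equation}
along orbits in $N'$, and some $\mu\in\Gamma(g)$ has $\Lambda_p(g,\mu)\ge\kappa w_p-\beta$.

Let $m_0$ be given by Lemma \ref{linear}. Let $L^R$ be the compact set of $x\in L$ having subspaces $X,Y\subset V_x$, of dimensions $p$ and $d'-p$, such that
$$\|Df^{m_0}|_{Df^tY}\|\le\tfrac12\mathfrak m(Df^{m_0}|_{Df^tX})\qquad(0\le t\le R).$$
No measure in $\Gamma$ charges $\bigcap_RL^R$, because $V$ has no dominated splitting on the supports of ergodic members. By compactness, there is $R$ with $\mu(L^R)<1/10$ for all $\mu\in\Gamma$. Put $m=R+m_0+1$.

Let $T$ be large. Call $x\in L$ a \emph{site} if $f^{m+T}x\notin L^R$ and, on each of the intervals $[m,m+T]$ and $[2m+T,2m+2T]$, the average of every $\phi_i$ is less than $\kappa w_i+2\beta$ and that of $\phi_p$ is greater than $\kappa w_p-\sqrt\beta$. Since ergodic components of members of $\Gamma$ lie in $\Gamma$, subadditivity and compactness give
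$$\max_{\mu\in\Gamma}\int\big(S_T\phi_i/T-\kappa w_i-\beta\big)^+d\mu\to0\qquad(T\to\infty).$$
So, by Markov's inequality, the sites have measure greater than $3/4$ for every $\mu_0\in\Gamma$ with $\int\phi_p\,d\mu_0\ge\kappa w_p-2\beta$. Choose a continuous $h:M\to[0,1]$, whose support meets $L$ only in sites, with $\int h\,d\mu_0\ge1/2$ for all these $\mu_0$.

Consider a center $z_i$ whose first $m$ iterates stay within $\delta^{1/3}$ of $L_\delta$, and whose attached point $y$ is not in $L^R$. Let $A_1,A_2$ be the restrictions of $Df^T$ to $V$ at $f^{-T}y$ and $f^my$. Let $X\subset V_y$ be the image of $p$ most expanded singular directions of $A_1$. Let $Y\subset V_y$ be the pullback by $Df^m$ of $d'-p$ least expanded singular directions of $A_2$. Either $X\cap Y\ne0$ already, or Lemma \ref{linear} applies on a subinterval of $[0,m)$ to the norms $|v|_t=\|Df^tv\|$. Extend the twists to be constant along the other bundles, and insert them at $z_i$. This gives maps $h_{i,t}$, $0\le t<m$.

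Activate each such center independently with probability $1/T$. Cancel an activated center $z_i$ if $B_i$ intersects $f^t(B_{i'})$ for some activated $z_{i'}$ and $0\le t\le m$, with $(i',t)\ne(i,0)$. For the remaining centers the sets $f^t(B_i)$ are disjoint. On them put $f_\omega=f^{t+1}\circ h_{i,t}\circ f^{-t}$, and elsewhere put $f_\omega=f$.

This is a random $C\eps$-perturbation, with memory $2m$ in (P2). Up to $o(1)$, its derivative is $Df$ times a map that preserves every bundle and has determinant one on it. So $g_\omega\to f$ weakly, and the invariant bundles of $g_\omega$ converge to those of $f$. By Lemmas \ref{states}(b) and \ref{generic}, (A) holds with $P_0=0$, and limits of measures in $\Gamma(g_\omega)$ lie in $\Gamma$.

Call $x$ \emph{successful} if $h(x)>0$ and the following holds during $[0,2m+2T]$. The orbit comes within $4\delta$ of only one activated center, and only at time $m+T$, when it is within $\delta$ of it. This center is not cancelled, and the phases at the orbit are favorable in the sense of Lemma \ref{linear}, with a fixed margin. At each step the orbit is within $4\delta$ of boundedly many centers, and cancellation has probability $O_m(1/T)$. So for $x$ as in Lemma \ref{azuma} with $h(x)>0$, success has conditional probability at least $c/T$, where $c$ is independent of $\eps,m,T$.

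Apply Lemma \ref{azuma} and Proposition \ref{transfer} to $\psi_\omega=ch/T-1_{\rm success}$, with $\alpha=0$. Take the resulting $g=g_\omega$, and $\mu\in\Gamma(g)$ with $\Lambda_p(g,\mu)\ge\kappa w_p-\beta$. By \eqref{upper}, the limits of $\mu$ as $\delta\to0$ are among the measures $\mu_0$ above. So the $\delta^2$-neighborhood of the successful points has $\mu$-measure at least $c/(3T)$. Visits to it are at least $T$ apart. Hence disjoint successful windows occur with average frequency at least $c/(10T)$.

In a successful window, the middle factor $B$ sends the top singular direction of $\wedge^pA_1$ into the orthogonal complement of that of $\wedge^pA_2$. Writing $\sigma_2$ for the second singular value,
$$\|\wedge^p(A_2BA_1)\|\le\|\wedge^pB\|\big(\|\wedge^pA_2\|\,\sigma_2(\wedge^pA_1)+\sigma_2(\wedge^pA_2)\,\|\wedge^pA_1\|\big).$$
We have $\sigma_2(\wedge^pA)^2\le\|\wedge^{p-1}A\|\,\|\wedge^{p+1}A\|$ and $w_{p-1}+w_{p+1}=2w_p-2$. So, for small $\delta$, the value of $\gamma_p$ on the window is at most $T(2\kappa w_p-\kappa+4\beta)+O_{m,T_0}(1)$. By the definition of sites, this is at least $\kappa T/2$ below the Birkhoff sum of $\phi_p$ on the window. Using \eqref{upper} between the windows, we get
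$$\Lambda_p(g,\mu)\le\kappa w_p+3\beta-c\kappa/30<\kappa w_p-\beta .$$
This contradiction proves Step 1.

\smallskip
Put $\chi_j(g,\mu)=\int\log|\det Dg|_{E_j}|\,d\mu$.

\emph{Step 2: for $2\le j\le l$, neither $\max_\Gamma\chi_j$ nor $\min_\Gamma\chi_{j-1}$ is zero.}
By Step 1, all measures in $\Gamma$ have positive exponents along $E_l$. So we may adjust the frame as in \eqref{nosur}. With $\sigma=\delta^\eps$, that inequality gives (A) with $P_0=0$ for every random perturbation of small size.

At each center within $\delta^{1/3}$ of $L_\delta$, choose unit vectors $u\in E_{j-1}$ and $u'\in E_j$. Let $\xi,\xi'$ be the corresponding orthogonal coordinates on these bundles, extended by zero on the others. Put $v=u+u'$, $w=u'$ and $\eta=\xi'-\xi$, so that $\eta(v)=0$ and $\eta(w)=1$. Insert $H=-\eps\cos(\eta+\theta_i)$ with a uniform phase $\theta_i$. The resulting map $h_i$ has derivative
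$$I+\eps\rho_i\cos(\eta(y)/s+\theta_i)\,v\otimes\eta+o(1).$$
Let $f_\omega$ be $f$ composed with all the $h_i$ in a fixed order. Up to $o(1)$, each factor preserves $E_{j-1}\oplus E_j$, with determinant one, and fixes the other bundles. So for invariant measures $\mu$ on $L_\delta$, the sum $\chi_{j-1}+\chi_j$ for $g_\omega$ equals the integral of the corresponding log-Jacobian of $f$, up to $o(1)$.

Let $D_T(x)$ be the determinant of the $E_j\to E_j$ block of $Dg_\omega^T(x)$, divided by that of $Df^T(x)$. Let $\phi_j$ be a continuous extension of $\log|\det Df|_{E_j}|$. By domination the images of $E_j$ have slope $O(\eps)$ over $E_j$, and
$$\chi_j(g_\omega,\mu)=\int\big(\phi_j+T^{-1}\log D_T\big)\,d\mu+O(1/T)+o(1).$$
Each factor multiplies $D_T$ by $1+\eps\rho_ib\cos\theta+o(1)$. Here $b=1+O(\eps)$ depends only on earlier factors and $\theta$ is a fresh uniform phase. At each step some $\rho_i$ equals $1$. So, by Lemma \ref{azuma}, (B) holds for $T^{-1}\log D_T$ with $\alpha=-c\eps^2$.

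For any continuous $\phi$, (B) also holds with $\alpha=\max_\Gamma\int\phi\,d\mu$. To see this, replace $h_i$ by the map $\tilde h_i$ whose value at $y$ is $h_i(y)$ computed with the phase $\theta_i-\eta(y)/s$. The law of the image of each point is unchanged. A simple segment uses each phase at most once, so the law of simple segments is unchanged too. The maps $\tilde h_i$ are $O(s/\delta)$-close to the identity in $C^1$. So \eqref{area} and Lemma \ref{states}(b) apply to the modified perturbation and give (B).

Take $T\gg\eps^{-2}$. Apply Proposition \ref{transfer} to $\phi_j+T^{-1}\log D_T$, and separately to $-\phi_{j-1}+T^{-1}\log D_T$. We find maps $g,g'$, both $C\eps$-close to $f$, with
$$\chi_j\le\max_\Gamma\chi_j-c\eps^2/2\ \text{ on }\Gamma(g),\qquad \chi_{j-1}\ge\min_\Gamma\chi_{j-1}+c\eps^2/2\ \text{ on }\Gamma(g').$$
The conditions ``$\chi_j<0$ on $\Gamma(g)$'' and ``$\chi_{j-1}>0$ on $\Gamma(g)$'' are open in $g$, and $f$ is on the boundary of neither set. This proves Step 2.

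\smallskip
\emph{Step 3.} Ergodic members of $\Gamma$ have positive entropy, hence exponents of both signs. By Step 1, $\chi_1<0<\chi_l$ on $\Gamma$. Let $j<l$ be the largest index with $\min_\Gamma\chi_j\le0$. The minimum is negative by Step 2. An ergodic measure attaining it is regular, with $E^+=E_{j+1}\oplus\dots\oplus E_l$. In the same way, if $j'>1$ is the least index with $\max_\Gamma\chi_{j'}\ge0$, there is a regular member with $E^+=E_{j'}\oplus\dots\oplus E_l$.

If the two coincide, then $j'=j+1$. So $\chi_j<0<\chi_{j+1}$ on all of $\Gamma$, and every ergodic member is regular. \hfill$\Box$

\subsection{End of the proof}

We use two consequences of the connecting lemmas \cite{CMP,BC}, valid for generic $f$ in both categories.
\begin{itemize}
\item[(G1)] The closure of the unstable manifold of a hyperbolic periodic orbit has arbitrarily small trapping neighborhoods. In the conservative case it is $M$.
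\item[(G2)] If hyperbolic periodic orbits $p,p'$ lie in one chain recurrence class and $\dim W^u(p')\ge\dim W^u(p)$, then $W^u(p')$ meets $W^s(p)$ transversally.
\end{itemize}

Let $\nu$ be a regular measure of $f$. It is a limit of hyperbolic periodic orbits, both weakly and in the Hausdorff sense \cite[Proposition 1.4]{Cr}. We also use the following standard fact.
\begin{itemize}
\item[(H)] Let $g$ be near $f$. All ergodic measures of $g$ near $\nu$ that are supported near $\supp\nu$ are regular, with the same $\dim E^+$. Any two of them are homoclinically related: on sets of positive measure, their local stable and unstable discs cross in both directions.
\end{itemize}
Indeed, for a large $q$, the bounds $\|Dg^q|_{E^-}\|\le e^{-cq}$ and $\mathfrak m(Dg^q|_{E^+})\ge e^{cq}$ hold on most of each of these measures. By the maximal ergodic inequality and domination, points in a set of measure greater than $1/2$ have stable and unstable discs of a uniform size \cite[Section 8]{ABC}. For two close measures these sets contain close points.

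\begin{Lem}\label{regular}
The support of a regular state $\nu$ of $f$ is a quasi-attractor. It contains a periodic orbit homoclinically related to $\nu$, and it supports no other regular state.
\end{Lem}

{\bf Proof.} Let $Q=\supp\nu$, and fix a periodic orbit $p$ so close to $\nu$ that (H) applies to it. Let $N'\in\mathcal N$ be a small neighborhood of $Q$. The $C^2$ maps satisfying Lemma \ref{generic} are $C^1$-dense, by \cite{Av} in the conservative case. Let $g$ be such a map near $f$.

By continuity at $f$ of the set of states on $N'$, the map $g$ has a state on $N'$ near $\nu$. Since $\nu$ is ergodic, some ergodic component $\nu_g$ of it is near $\nu$. By (H), $\nu_g$ is a regular state, so it satisfies Pesin's formula. By \cite{LY} it is an SRB measure with positive densities on its unstable manifolds, and these lie in its support. It is homoclinically related to the continuation $p_g$. The inclination lemma gives $W^u(p_g)\subset\supp\nu_g\subset N'$.

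Let $g\to f$ and then shrink $N'$. We get $W^u(p)\subset Q$. Since $Q$ is transitive, it is contained in every trapping region that it meets. By (G1), $Q=\overline{W^u(p)}$, and this is a quasi-attractor.

Let $\nu'$ be another regular state on $Q$, with corresponding $p'$ and $\nu'_g$. Its support is a quasi-attractor, hence equals $Q$. We may assume $\dim W^u(p')\ge\dim W^u(p)$. By (G2) and the inclination lemma, typical unstable manifolds of $\nu_g'$ cross a positive measure family of stable discs of $\nu_g$ transversally. By absolute continuity of the stable lamination, a set of positive volume in such an unstable manifold lies in the basin of $\nu_g$. Almost every point of it lies in the basin of $\nu'_g$. This is Hopf's argument, as in \cite{HHTU}, and it gives $\nu_g=\nu'_g$. Letting $g\to f$, we get $\nu=\nu'$. \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{main}.} Fix a volume expanding frame for $K$. We first note a consequence of Proposition \ref{exist}.

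\begin{itemize}
\item[$(*)$] Let $O\subset N$ be open and let $X$ be a rule. If some state is supported in $O\cap X(f)$, then some regular state is.
\end{itemize}
Among the ergodic states supported there, choose one whose support has a finest dominated splitting with the largest number of bundles. The top bundle is contained in $F$ and carries its largest exponents, so it expands volume. A small neighborhood $N'\subset O$ of this support then satisfies the hypotheses of Proposition \ref{exist}. This proves $(*)$.

We now prove three claims about states supported in $\inter N$.

\smallskip
{\bf Claim 1.} The support of an ergodic state is a quasi-attractor.

Let $O$ be the interior of a small neighborhood in $\mathcal N$ of the support. Declare admissible the trapping regions whose closures lie in $O$. If none of them contains the support, then none meets it, and it lies in $X(f)$. By $(*)$, there is a regular state supported in $O\cap X(f)$. By Lemma \ref{regular}, its support lies in an admissible region, a contradiction.

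\smallskip
{\bf Claim 2.} A regular state $\nu$ is the only state in some trapping neighborhood of its support $Q$.

Let $p\subset Q$ be the periodic orbit of Lemma \ref{regular}. Declare admissible for $g$ the trapping regions whose closures avoid $p_g$. By Claim 1, the ergodic states in $X(f)$ near $Q$ are exactly those with support $Q$. By Proposition \ref{exist} and Lemma \ref{regular}, $\nu$ is the only state on $Q$.

By semicontinuity, all ergodic states supported close enough to $Q$ are close to $\nu$. By (H), they are homoclinically related to $\nu$. Their supports are quasi-attractors, so they equal $Q$. This proves the claim.

\smallskip
{\bf Claim 3.} Every ergodic state is regular.

Declare a trapping region $U$ with $\overline U\subset\inter N$ admissible for $g$ if its maximal invariant set has a dominated splitting $E^-\oplus E^+$ such that, for some $q$, all states of $g$ in $U$ satisfy
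$$\int\log\|Dg^q|_{E^-}\|\,d\mu<0<\int\log\mathfrak m(Dg^q|_{E^+})\,d\mu .$$
This is a rule, by Lemma \ref{states}. An ergodic state that is not regular is supported in $X(f)$. By $(*)$, a regular state is then supported in $X(f)$. By Claim 2 its support lies in an admissible region, a contradiction.

\smallskip
A compact neighborhood of $K$ in $\inter N$ carries only finitely many ergodic states. Otherwise distinct ones would converge to a state. This limit would charge the trapping region given by Claim 2 for one of its components, and so would the late terms of the sequence. Being ergodic, they would be supported in that region, which is impossible.

Let $\mu_1,\dots,\mu_s$ be the ergodic states on $K$, and let $V$ be a compact neighborhood of $K$ carrying no other. Let $U_i\subset V$ be small disjoint trapping regions as in Claim 2.

Let $g\in\Diff^1(M)$ be close to $f$. Its states on $V$ are close to the convex hull of the $\mu_i$, and there are none if $s=0$. By Lemma \ref{states}(c), almost every $x$ with $\omega_g(x)\subset V$ enters some $U_i$.

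In $U_i$ we use a frame for the bundle of the finest dominated splitting of $\supp\mu_i$ that carries the largest exponents. The exponents of $\mu_i$ along it are positive. For fixed $g$ and $\sigma$ we have $\Delta=e^{o(n)}$. So \eqref{nosur} and Lemma \ref{states}(a) give $R_g\le0$ on the measures in $U_i$.

For almost every $x\in U_i$, every limit $\mu$ of $e_n(x)$ is a state, both for this frame and for a frame for $E^+$. By Lemma \ref{states}(e) its ergodic components are states for the first frame, so they are close to $\mu_i$. By (H), they are regular, and their unstable bundle is the continuation of $E^+$. Lemma \ref{states}(d) for $E^+$, together with Ruelle's inequality, gives Pesin's formula for $\mu$. This proves (2).

For $g=f$ the only state in $U_i$ is $\mu_i$, which proves (1). If $g$ is $C^2$, almost every component of $\mu$ satisfies the formula and is an SRB measure by \cite{LY}. By (H) and Hopf's argument, all such components in $U_i$ coincide. This proves (3). \hfill$\Box$

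\section{Proofs of Theorems \ref{three} and \ref{cons}}

We need three known results.
\begin{itemize}
\item[(i)] For generic $f$, a chain recurrence class either has a nontrivial dominated splitting or is in the closure of the set of sinks and sources \cite{ABC0}.
\item[(ii)] For generic $f$, every ergodic measure is a limit of periodic orbits, with convergence of the supports and of the exponents \cite{ABC}.
\item[(iii)] Suppose that periodic orbits with periods tending to infinity converge in the Hausdorff sense to a set $\Lambda$. Then perturbations tending to zero in $C^1$ replace their exponents by the mean values over the bundles of the finest dominated splitting of $\Lambda$ \cite[Theorem 2]{BB}.
\end{itemize}

{\bf Proof of Theorem \ref{three}.} Let $f$ be generic with finitely many sinks and sources. Sources are volume expanding, with $E=0$. Let $\mathcal C$ be a class that is neither a sink nor a source. By Corollary \ref{cor}, it suffices to show that $\mathcal C$ is volume expanding. The closure of the set of sinks is lower semicontinuous, hence continuous at $f$. So no small perturbation of $f$ has a sink near $\mathcal C$.

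By (i), the top bundle $F$ of the finest dominated splitting on $\mathcal C$ has dimension $1$ or $2$. Suppose that it does not expand volume. Then there is an ergodic $\mu$ on $\mathcal C$ whose exponents along $F$ have nonpositive sum. If its largest exponent is nonpositive, (ii) and Franks' lemma create a sink near $\mathcal C$, which is impossible. So $\dim F=2$ and $\lambda_1>0>\lambda_2>\lambda_3$.

We find periodic orbits, with periods tending to infinity, that converge weakly to $\mu$ and converge in the Hausdorff sense to a set on which $F$ has no dominated splitting. If $F$ has none on $\supp\mu$, use (ii). Otherwise $\mu$ is regular. Then, by \cite[Proposition 1.4]{Cr} and \cite{BC}, $\mathcal C$ is the homoclinic class of periodic orbits that converge to $\mu$. Horseshoes in this class contain periodic orbits that converge weakly to $\mu$ and converge to $\mathcal C$ in the Hausdorff sense.

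By (iii), we can make both exponents of these orbits along $F$ equal to $(\lambda_1+\lambda_2)/2+o(1)$, and $\lambda_1+\lambda_2\le0$. Franks' lemma again creates a sink near $\mathcal C$. This contradiction completes the proof. \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{cons}.} Let $f$ be a generic conservative map with a nontrivial dominated splitting $TM=E\oplus F$. For every ergodic measure the exponents have sum zero, and those along $F$ exceed those along $E$ by a fixed amount. So $M$ is volume expanding. The only nonempty trapping region is $M$, so Theorem \ref{main} applies with $s=1$.

Take the union, over these $f$, of the conservative maps in the neighborhoods given by parts (2) and (3). This set is open and dense. Let $g$ belong to it and let $\nu\ll\Leb$ be $g$-invariant. For $\nu$-almost every $x$, the measures $e_n(x)$ converge to the ergodic component of $\nu$ at $x$. By (2), this component is hyperbolic and satisfies Pesin's formula. Integrating over the components gives the formula for $\nu$. The last assertion is (3). \hfill$\Box$

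\renewcommand{\refname}{References.}
\end{document}
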